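\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,times}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\Pr}{\mathbf{Pr}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\He}{\mathrm{He}}
\newcommand{\eps}{\epsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Entropy Estimation and Learning in High Dimensions\\ Require Nearly Quadratic Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Aliakbarpour et al.\ (NeurIPS 2022) showed that entropy over a finite alphabet can be estimated with memory for only $O(1)$ samples, at a small cost in sample complexity. We prove that in $\R^d$ the cost is an arbitrarily large polynomial, and that it persists until the memory is nearly quadratic. Estimating the entropy of a mixture of $r$ Gaussians with $S$ bits requires $d\cdot\Omega(d^2/S)^{(r-1)/2}$ samples, on a class where $O_r(d)$ samples otherwise suffice. More generally, every hidden-direction problem with a bounded likelihood ratio that matches $k$ Gaussian moments, for a large enough constant $k$, requires $d^{\Omega(k)}$ samples with $d^{1.99}$ bits. Thus the standard construction for statistical query lower bounds gives unconditional lower bounds for streaming algorithms. The bounds for learning allow polynomially many passes. For example, agnostically learning halfspaces to excess error $\alpha$ with $d^{1.99}$ bits requires $d^{\Omega(1/\alpha^2)}$ samples.
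\end{abstract}

\section{Introduction}

A \emph{streaming algorithm} for a statistical problem reads i.i.d.\ samples one at a time and keeps a bounded number of bits between them. The basic question about this model is how many extra samples the bound on memory costs. For estimating entropy over an alphabet of size $N$ to within $\pm\eps$, the cost is small. Acharya et al.\ \cite{ABIS19} gave an algorithm using $O(1)$ words, where a word can hold one sample. Aliakbarpour, McGregor, Nelson and Waingarten \cite{AMNW22} reduced its sample complexity to $(N/\eps^2)\cdot\mathrm{polylog}(1/\eps)$, which for constant $\eps$ is within a factor $O(\log N)$ of the unconstrained optimum. For learning parities, on the other hand, the cost is exponential \cite{SVW16,Raz19}, and the same holds for every problem whose matrix is a strong enough two-source extractor \cite{Raz17,GRT18}.

In this work we consider real-valued data in high dimension. Much of what is known about the difficulty of such problems comes from a single construction, due to Diakonikolas, Kane and Stewart \cite{DKS17}. The distribution is standard Gaussian in $\R^d$ except along a \emph{hidden direction} $\theta$, where it follows a different law with the same first $k$ moments. About $d$ samples determine $\theta$, yet statistical query algorithms have complexity $d^{\Omega(k)}$. This construction underlies lower bounds for Gaussian mixtures, robust estimation and agnostic learning \cite{DKS17,DKPZ21}. These bounds do not apply to an algorithm that can look at individual samples and store them. Our goal is to answer the question: \emph{is moment matching an obstacle for every algorithm that cannot store the whole data set?}

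\paragraph{Our Contribution.} We show that it is. Let $S$ be the number of bits of memory times the number of passes. Our lower bounds for testing and entropy estimation are for one pass, and those for learning are for any number of passes. Running time is unrestricted.

Our first result (Theorem~\ref{thm:mix}) is for mixtures of $r\ge 2$ Gaussians. For $rd\le S\le cd^2$, learning the mixture, or estimating its entropy to within one bit, requires
\[ n\ \ge\ d\cdot (cd^2/S)^{(r-1)/2} \]
samples. With $r=\Theta(d)$ components this means $\Omega(d^2)$ bits or $2^{\Omega(d)}$ samples, as for parities. For fixed $r$ we determine both ends of the tradeoff for entropy estimation on the class of hidden-direction mixtures, up to a factor $\log d$. With $O(1)$ words\footnote{A word now has $O(d\log d)$ bits, which holds one sample to inverse polynomial precision.} the sample complexity is $\tilde\Theta(d^r)$, and with $O(d)$ samples the space complexity is $\tilde\Theta(d^2)$.

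Our main result (Theorem~\ref{thm:main}) applies to \emph{every} hidden-direction problem, labeled or not, whose likelihood ratio is bounded by a constant and which matches a sufficiently large number $k$ of moments. For $0<\gamma\le 1/2$ and $\eps>0$,
\[ S\le d^{2-\gamma-\eps}\quad\text{implies}\quad n> d^{\gamma k}. \]
At $\gamma=1/2$ this is optimal up to a factor $O(d)$. Indeed, if moment $k+1$ of an unlabeled instance differs, then $O(d^{k/2+1})$ samples and $O(1)$ words suffice for testing (Appendix~\ref{app:upper}). As consequences, we obtain nearly quadratic space lower bounds for agnostically learning halfspaces and for learning small neural networks under the Gaussian distribution.

We remark that earlier memory lower bounds for Gaussian data are of a different kind. For noiseless regression to accuracy $\eps$, subquadratic space forces $\Omega(d\log\log(1/\eps))$ samples \cite{SSV19}, recently improved to $\Omega(d\log(1/\eps))$ \cite{Ope26}. Dudeja and Hsu \cite{DH24} bound the product of samples, passes and memory for tensor PCA, and for hidden-direction problems whose signal strength tends to zero sufficiently fast with $d$. Garg et al.\ \cite{GHPS26} prove product bounds for sparse planted structures. At constant signal strength, superpolynomial lower bounds on \emph{time} are known under lattice assumptions \cite{BRST21}. We know of no earlier $d^{\Omega(k)}$ sample lower bound for these problems that allows polynomially many words of memory.

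\paragraph{Overview of Approach.} We follow the outline of \cite{Raz17,GRT18}. We fix a memory state that knows too much about $\theta$, and show that it is extremely unlikely by tracking a high moment of the progress towards it. One sample $x$ multiplies the progress by $p_\nu(x)=\E_{\theta\sim\nu}L(\ip{\theta}{x})$, where $L$ is the likelihood ratio and $\nu$ is some distribution carrying about $\ell$ bits of information on $\theta$. If the $q$-th moment of $p_\nu$ is close to $1$, we get a lower bound for space about $q\ell$.

For Gaussian data the extractor property that would give this moment bound is false. If $\nu$ is uniform on a spherical cap, its mean $m$ has length about $\sqrt{\ell/d}$. Then $\ip{m}{x}$ has constant size with probability $e^{-O(d/\ell)}$, and such a sample changes the progress by a constant factor. This limits the argument to $q\ell=O(d)$, which is too little space for even one sample.

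Section~\ref{sec:simple} starts from the observation that only \emph{increases} in progress matter. For the mixture given by Gauss--Hermite quadrature, shifting a Gaussian essentially never increases the expectation of $L$, and this yields the moment bound in a few lines. Section~\ref{sec:general} treats general instances, where caps really can gain weight. The total gain is limited, since few samples can be aligned with any one vector $m$. We give each $m$ a budget and charge aligned samples against it. The remaining budget is a strongly convex function of $m$. Its Legendre transform gives a new progress measure that is still linear in the likelihood, and under which $\nu$ is automatically concentrated around a center that we can charge.

\section{A Simple Lower Bound and Analysis}\label{sec:simple}

Throughout, $Z$ is a standard normal variable, $\pi$ is the uniform distribution on the unit sphere of $\R^d$, and $\Pi_W$ is the projection onto a subspace $W$. The letter $C$ denotes absolute constants that may change from line to line. We use standard Gaussian concentration and hypercontractivity \cite{Led01,OD14}.

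An \emph{instance} consists of a distribution on labels $y$, which is trivial for unlabeled problems, and a measurable function $L(z,y)\ge0$. It is \emph{bounded by $B$} if $L\le B$. It \emph{matches $k$ moments} if $\E[L(Z,y)Z^j]=\E[Z^j]$ for all $y$ and $0\le j\le k$. Under the null distribution $\DD_0$, a sample is $x\sim N(0,I_d)$ with an independent label. For a unit vector $\theta$, the distribution $\DD_\theta$ has density $L_\theta=L(\ip{\theta}{x},y)$ with respect to $\DD_0$. We write $\E_0$ and $\Pr_0$ when the samples come from $\DD_0$. Every estimate about a single sample will be proved for an arbitrary fixed label, so we omit labels from the notation.

An algorithm has \emph{space $S$} if it makes $P$ passes over $n$ samples in the same order, keeps $s$ bits between samples, and $Ps\le S$. Its update rules are arbitrary measurable functions, which may depend on the time and on free random bits. Its output is a function of its final state and the random bits. We consider two tasks, each to be solved with probability $2/3$ for every $\theta$.
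\begin{itemize}
\item \emph{Testing}: in one pass, decide whether the samples come from $\DD_0$ or from $\DD_\theta$.
\item \emph{Learning with advantage $\alpha$}: given samples from $\DD_\theta$, output either a unit vector $\hat\theta$ with $|\ip{\hat\theta}{\theta}|\ge\alpha$, or a $[0,1]$-valued function $\phi$ of one sample with $\E_{\DD_\theta}\phi-\E_{\DD_0}\phi\ge\alpha$.
\end{itemize}
The second kind of output covers improper prediction and density estimation. In the proofs we draw $\theta\sim\pi$, so we may fix the random bits.

\begin{theorem}\label{thm:mix}
There is an absolute constant $c>0$ such that for every $r\ge2$ there is an unlabeled instance with the following properties. Each $\DD_\theta$ is a mixture of $r$ Gaussians with a common covariance, and its differential entropy is at least $3$ bits below that of $\DD_0$. Testing, or learning with advantage $0.1$, in space $S$ requires
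\begin{enumerate}
\item[(a)] $n\ge d\,(cd^2/S)^{(r-1)/2}$ samples if $rd\le S\le cd^2$;
\item[(b)] $n=\Omega(d^{r+1}/S)$ samples if $r$ is fixed and $d\le S\le d^{1.1}$.
\end{enumerate}
\end{theorem}

An estimate of the entropy to within one bit solves the testing problem, so it is subject to the same bounds. The analysis has three steps. We first study distributions that carry little information about $\theta$. We then reduce testing and learning to a property of single memory states. Finally, we verify this property for the mixture. The first two steps apply to any instance that is bounded by $B$ and matches $k$ moments.

\subsection{Spread Distributions}

We will use the following fact several times. If $X\ge 0$ and $\E e^X\le e^a$, then for integers $j\ge1$,
\begin{equation}\label{eq:mgf}
\|X\|_j\le a+j,
\end{equation}
because $(X-a)_+^j\le j!\,e^{X-a}$. We identify distributions on the sphere with their densities with respect to $\pi$.

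\begin{lemma}\label{lem:spread}
Suppose $\|\nu\|_{L^2(\pi)}\le e^\Lambda$, and let $\theta,\theta'\sim\nu$ be independent. For every subspace $W$ and integer $j\ge1$,
\[ \big\|\,|\Pi_W\theta|^2\big\|_j\le \frac{8(\Lambda+\dim W+j)}{d},\qquad \|\ip{\theta}{\theta'}\|_j\le \frac{8\Lambda}{d}+10\sqrt{\frac jd}. \]
\end{lemma}

\begin{proof}
The length and direction of $X\sim N(0,I_d)$ are independent, so Jensen's inequality gives
\begin{equation}\label{eq:beta}
\E_\pi e^{d|\Pi_W\theta|^2/4}\le \E e^{|\Pi_WX|^2/4}=2^{\dim W/2}.
\end{equation}
By Cauchy--Schwarz, $\E_\nu e^{d|\Pi_W\theta|^2/8}\le e^{\Lambda+\dim W}$. The first bound follows from \eqref{eq:mgf}.

For the second bound we may assume $j<d$. Let $X,X'$ be standard Gaussian vectors with correlation $\lambda\in[-\frac12,\frac12]$. Hypercontractivity gives $\E[\nu(X/|X|)\,\nu(X'/|X'|)]\le\|\nu\|_{1+|\lambda|}^2\le e^{4\Lambda|\lambda|}$. The density of $(X,X')$ with respect to an independent pair is at least
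\[ \exp\left(\frac{2\lambda\ip{X}{X'}-\lambda^2|X|^2-\lambda^2|X'|^2}{2(1-\lambda^2)}\right). \]
Apply Jensen's inequality to the two lengths, add the bounds for $\pm\lambda$, and use $(\E|X|)^2\ge d/2$. For $0<\lambda\le\frac12$ this gives $\E e^{\lambda d|\ip{\theta}{\theta'}|/2}\le 2e^{4\Lambda\lambda+2\lambda^2d}$. Now use \eqref{eq:mgf} with $\lambda=\frac12\sqrt{j/d}$.
\end{proof}

Fix a parameter $\ell\ge1$, and call a distribution $\nu$ \emph{spread} if $\|\nu\|_{L^2(\pi)}\le e^{6\ell}$. Define
\[ p_\nu(x)=\E_{\theta\sim\nu}L_\theta(x),\qquad K(\theta,\theta')=B|\ip{\theta}{\theta'}|^{k+1},\qquad \kappa=\sup_{\nu\text{ spread}}\E_{\nu\times\nu}K. \]
In the orthonormal Hermite basis, $L=1+\sum_{j>k}a_jh_j$ with $\sum a_j^2\le \E L(Z)^2\le B$. Hence
\begin{equation}\label{eq:corr}
\E_0[L_\theta L_{\theta'}]=1+\sum_{j>k}a_j^2\ip{\theta}{\theta'}^j\le 1+K(\theta,\theta').
\end{equation}
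So for spread $\nu$, the variable $p_\nu$ has mean $1$ and variance at most $\kappa$ under $\DD_0$. The polynomial $1+u+u^2$ is positive everywhere, and is at least $e^u$ for $u\le1$. Taking $u=q(p_\nu-1)$ gives, for every $q\ge1$,
\begin{equation}\label{eq:bulk}
\E_0\big[p_\nu^q\,\ind\{p_\nu\le 1+1/q\}\big]\le 1+q^2\kappa .
\end{equation}

\subsection{Reducing to a Single Memory State}

A \emph{program} is a deterministic one-pass machine with finitely many states and a fixed initial state. Let $V_t$ be its state after $t$ samples. We fix a class of \emph{regular} sequences of samples that is closed under taking subsequences. For Theorem~\ref{thm:mix}, all sequences are regular. Define, by recursion on $t$,
\begin{align*}
w_t(\theta)&=\ind\{(x_1,\dots,x_t)\text{ is regular}\}\ \prod_{i\le t}L_\theta(x_i)\ \prod_{i<t}\ind\{\theta\notin G_{i,V_i}\},\\
f_{t,v}(\theta)&=\E_0[w_t(\theta)\mid V_t=v],\qquad\qquad G_{t,v}=\{\theta: f_{t,v}(\theta)>e^\ell\}.
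\end{align*}
Thus $f_{t,v}$ is the likelihood ratio of the state $v$, where a run is discarded once its likelihood ratio has exceeded $e^\ell$. States of null probability zero have probability zero under every $\DD_\theta$, and we ignore them. Let $\bar w_t=w_t\ind\{\theta\notin G_{t,V_t}\}$ and $\bar f_{t,v}=f_{t,v}\ind\{\theta\notin G_{t,v}\}\le e^\ell$. We have $w_t\le\bar w_{t-1}L_\theta(x_t)$, and $V_t$ is a function of $(V_{t-1},x_t)$. Therefore
\begin{equation}\label{eq:step}
f_{t,v}(\theta)\le\E_0[\bar f_{t-1,V_{t-1}}(\theta)L_\theta(x_t)\mid V_t=v]\le Be^\ell .
\end{equation}

\begin{definition}
An instance is \emph{$(n,S,\ell)$-hard} if, for every program, every $t\le n$ and every state $v$ with $\Pr_0[V_t=v]\ge e^{-3S-4\ell}$, we have $\pi(G_{t,v})\le e^{-4\ell}$.
\end{definition}

Let $\delta_0=2BSn^2e^{-\ell}+\sup_\theta\Pr_{\DD_\theta}[(x_1,\dots,x_n)\text{ is not regular}]$.

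\begin{lemma}\label{lem:learn}
On an $(n,S,\ell)$-hard instance with $\theta\sim\pi$, an algorithm with $n$ samples and space $S$ achieves advantage greater than $\max\{\sqrt\kappa,\sqrt{12\ell/d}\}$ with probability at most $\delta_0+e^{-\ell}$.
\end{lemma}

\begin{proof}
Let $M^j_t$ be the list of the algorithm's states after $t$ samples in passes $1,\dots,j$. Let $\mathcal P(j,t,u)$ be the program that starts from a list $u$ of $j$ states, reads $x_{t+1},x_{t+2},\dots$, and updates entry $i$ by the rules of pass $i$. For $t_1<t_2$, call $(j,t_1,t_2)$ a \emph{violation} if $\theta$ lies in the set $G_{t_2-t_1,M^j_{t_2}}$ of the program $\mathcal P(j,t_1,M^j_{t_1})$. A violation is \emph{first} if it minimizes $j$ and, subject to that, $t_2$.

Fix $(j,t_1,t_2)$ and a value $\sigma$ of the triple $(M^j_0,M^j_{t_1},M^j_{t_2})$. There are at most $2^{3S}$ such values. Each pass starts where the previous one ended, so $\sigma$ also determines $M^{j-1}_n$. By induction on the passes, the triple equals $\sigma$ if and only if the following three events hold, with the lists prescribed by $\sigma$:
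\begin{itemize}
\item $E_1$: the program $\mathcal P(j,0,M^j_0)$ is in state $M^j_{t_1}$ after sample $t_1$;
\item $E_2$: the program $\mathcal P(j,t_1,M^j_{t_1})$ is in state $M^j_{t_2}$ after sample $t_2$;
\item $E_3$: the program $\mathcal P(j-1,t_2,M^{j-1}_{t_2})$ is in state $M^{j-1}_n$ after sample $n$.
\end{itemize}
These events concern disjoint blocks of samples, which are independent given $\theta$.

Suppose the stream is regular and $(j,t_1,t_2)$ is a first violation. Then all three blocks are regular. The first and third programs have no violation at any time, and the second has one only at its last step. So, given $\theta$, the probability that all of this happens with the value $\sigma$ is at most
\[ \Pr_0[E_1]e^\ell\cdot\Pr_0[E_2]\,Be^\ell\,\ind\{\theta\in G\}\cdot\Pr_0[E_3]e^\ell=\Pr_0[\sigma]\,Be^{3\ell}\,\ind\{\theta\in G\}, \]
where $G$ is the set belonging to the last state of the second program. By hardness, either $\pi(G)\le e^{-4\ell}$ or $\Pr_0[\sigma]\le\Pr_0[E_2]< e^{-3S-4\ell}$. Averaging over $\theta$ and summing over $\sigma$ gives at most $2Be^{-\ell}$. There are at most $Sn^2$ choices of $(j,t_1,t_2)$. Hence, with probability at least $1-\delta_0$, the run is \emph{clean}, meaning that the stream is regular and there is no violation.

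The list $M^P_n$ determines $M^P_0$ and the output. As above, $\Pr[M^P_n=u\text{ and the run is clean}\mid\theta]\le e^\ell\,\Pr_0[M^P_n=u]$. It therefore suffices to show that a fixed output has the stated advantage only on a set $T$ of directions with $\pi(T)\le e^{-2\ell}$. For a vector $\hat\theta$, this follows from \eqref{eq:beta}. For a function $\phi$, suppose it fails. Then the uniform distribution $\nu$ on $T$ is spread and $\E_0[\phi\cdot(p_\nu-1)]>\sqrt\kappa$, contradicting Cauchy--Schwarz.
\end{proof}

\begin{lemma}\label{lem:test}
Consider an $(n,S,\ell)$-hard instance and an integer $J\ge1$, where $J=1$ or $k$ is odd. Suppose that
\[ \Xi:=\sum_{1\le j<J}\binom nj\E_{\pi\times\pi}K^j+\binom nJ\sup_{\nu\text{ spread}}\E_{\nu\times\nu}K^J\ \le\ \frac12 . \]
For a one-pass algorithm with $n$ samples and space $S$, the laws of the final state under $\DD_0$ and under $\DD_\theta$ with $\theta\sim\pi$ are within total variation distance $\sqrt{4\Xi+2\delta_0}$.
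\end{lemma}

\begin{proof}
View the algorithm as a program. Let $A_j(t)=\E_0\iint\bar f_{t,V_t}(\theta)\bar f_{t,V_t}(\theta')K(\theta,\theta')^j\,d\pi\,d\pi$ and $Y_t=\int\bar f_{t,V_t}\,d\pi$, so that $A_0(t)=\E_0Y_t^2$. For $j<J$, the kernel $K^j$ is nonnegative and positive semidefinite. Its quadratic form is therefore monotone and convex on nonnegative functions. So \eqref{eq:step} and \eqref{eq:corr} give $A_j(t)\le A_j(t-1)+A_{j+1}(t-1)$. Iterating,
\[ A_0(t)\le\sum_{j<J}\binom nj\E_{\pi\times\pi}K^j+\binom nJ\max_{t'\le n}A_J(t')\qquad(t\le n). \]
We have $\bar f_{t,V_t}\le\max\{1,Y_t\}\,\nu$ for some spread $\nu$: normalize if $Y_t\ge1$, and add the constant $1-Y_t$ otherwise. Hence $A=\max_tA_0(t)$ satisfies $A\le1+\Xi(1+A)$, and so $A\le 1+4\Xi$.

Under $\DD_\theta$ with $\theta\sim\pi$, each final state has at least $Y_n$ times its null probability. Moreover, $\E_0Y_n$ is at least the probability of a clean run, which is at least $1-\delta_0$. The distance is thus at most $\E_0(1-Y_n)_+\le(\E_0(Y_n-1)^2)^{1/2}\le\sqrt{4\Xi+2\delta_0}$.
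\end{proof}

\subsection{Bounding the Progress for Gaussian Mixtures}

\begin{lemma}\label{lem:progress}
Let $q\ge1$, and suppose $\E_0p_\nu^q\le\Gamma$ for every spread $\nu$. If $q\ell>3S+4\ell+\ln(n+1)+n\ln\Gamma$, then the instance is $(n,S,\ell)$-hard.
\end{lemma}

\begin{proof}
Suppose that $G=G_{t^*,v^*}$ has $\pi(G)>e^{-4\ell}$. Let $g=\ind_G/\pi(G)$ and $Y_t=\int gf_{t,V_t}\,d\pi$. Since $g\bar f_{t,V_t}\le e^{5\ell}$, the argument of the last proof gives $g\bar f_{t,V_t}\le\max\{1,Y_t\}\,\nu$ for a spread $\nu$ depending on $V_t$. By \eqref{eq:step} and Jensen's inequality, $\E_0Y_t^q\le\Gamma(1+\E_0Y_{t-1}^q)$. As $Y_0=1$ and $\Gamma\ge1$, we get $\E_0Y_{t^*}^q\le(n+1)\Gamma^n$. In the state $v^*$ we have $Y_{t^*}>e^\ell$. So $\Pr_0[V_{t^*}=v^*]\le(n+1)\Gamma^ne^{-q\ell}<e^{-3S-4\ell}$.
\end{proof}

To bound $\Gamma$, we consider the average of $L$ over a shifted and narrowed Gaussian,
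\[ U(\mu,\delta)=\E\,L\big(\mu+\sqrt{1-\delta}\,Z\big)\qquad(\mu\in\R,\ 0\le\delta\le1). \]
We use the Gauss--Hermite mixture of \cite{DKS17}. Appendix~\ref{app:mix} proves the following lemma about it. The point is that the bound on $U$ holds for \emph{all} shifts $\mu$.

\begin{lemma}\label{lem:mixture}
For every $r\ge2$ there is a mixture of $r$ Gaussians on $\R$, with standard deviation $1/(8r)$ and means in $[-2\sqrt r,2\sqrt r]$, whose density $L$ with respect to $N(0,1)$ matches $2r-1$ moments, is bounded by $C^r$, and satisfies $U(\mu,\delta)\le1+(C\delta)^r$ for all $\mu$ and $\delta$.
\end{lemma}

\begin{lemma}\label{lem:replica}
For this instance, every spread $\nu$ and integer $q\ge1$ satisfy $\ln\E_0p_\nu^q\le q\,\big(C(\ell+q+r)/d\big)^r$.
\end{lemma}

\begin{proof}
We have $\E_0p_\nu^q=\E\prod_{i\le q}L(\ip{\theta_i}{x})$, where $x$ and $\theta_1,\dots,\theta_q\sim\nu$ are independent. Let $W$ be the span of $\theta_1,\dots,\theta_{q-1}$. Condition on these vectors and on $\Pi_Wx$, which fixes the first $q-1$ factors. Given also $\theta_q$, the variable $\ip{\theta_q}{x}$ is Gaussian with some mean and with variance $1-|\Pi_W\theta_q|^2$. So the last factor has conditional expectation at most $1+\E_\nu(C|\Pi_W\theta|^2)^r$. Apply Lemma~\ref{lem:spread}, and repeat for the remaining factors.
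\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mix}]
Take the instance of Lemma~\ref{lem:mixture}. Along $\theta$, the entropy of each component is $\log_2(8r)$ bits below that of $N(0,1)$, and mixing adds at most $\log_2r$ bits. This gives the gap of $3$ bits.

For (a), let $\beta=S/d^2\le c$, and suppose $n\le d(c/\beta)^{(r-1)/2}$. Set $q=\ell=\lceil C_1\sqrt S\rceil$, where $C_1$ is a large constant and $c$ is chosen small afterwards. From $rd\le S\le d^2$ we get $r\le\sqrt S$, $\ln B\le C\sqrt S$, and $\ln n\le\ln d+rd/\sqrt S\le2\sqrt S$. Hence $\delta_0\le 0.001$. By Lemma~\ref{lem:replica},
\[ n\ln\Gamma\le q\ell\cdot\frac nd\cdot C\Big(\frac{C\ell}{d}\Big)^{r-1}\le q\ell\cdot C(2CC_1\sqrt c)^{r-1}\le\frac{q\ell}4 . \]
So the instance is $(n,S,\ell)$-hard by Lemma~\ref{lem:progress}. Since $r/d\le\beta$, Lemma~\ref{lem:spread} gives $\kappa\le(C\beta)^r$, and Lemma~\ref{lem:learn} rules out learning.

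For testing, take $J=\lceil S/(rd)\rceil$, so that $\beta\le rJ/d\le2\beta$. By Lemma~\ref{lem:spread}, the expectation of $K^j$ that appears in $\Xi$ is at most $(Crj/d)^{rj}$ for every $j\le J$. Since $n/d\le(c/\beta)^{r-1}$, the $j$-th term of $\Xi$ is at most
\[ \Big(erC^r\,\frac nd\,\Big(\frac{rj}d\Big)^{r-1}\Big)^j\le\big(erC^r(2c)^{r-1}\big)^j\le1000^{-j}. \]
The distance in Lemma~\ref{lem:test} is then below $1/3$, which rules out testing.

For (b), set $\ell=\sqrt d$, $q=\lceil8S/\sqrt d\rceil$ and $Q=q\lceil1+r\log_2d\rceil$. Then $\kappa=O(d^{-r})$. Since $Q^3=o(d^2)$, Lemma~\ref{lem:replica} gives $\E_0p_\nu^Q\le2$ for large $d$. Thus
\[ \E_0\big[p_\nu^q\,\ind\{p_\nu>1+1/q\}\big]\le2(1+1/q)^{q-Q}\le2d^{-r}. \]
With \eqref{eq:bulk}, this gives $\ln\Gamma=O(q^2d^{-r})$. If $n$ is at most a small constant times $d^{r+1}/S$, then $n\ln\Gamma\le q\ell/4$, $n\kappa\le0.001$ and $\delta_0=o(1)$. Apply Lemmas~\ref{lem:progress}, \ref{lem:learn} and \ref{lem:test} with $J=1$.
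\end{proof}

\section{Handling General Instances via Recentering}\label{sec:general}

The one-sided bound on $U$ is special to the mixture. It cannot hold, for example, in a nontrivial labeled problem with Gaussian inputs, since there $U$ averages to $1$ over the label. In this section we do without it.

\begin{theorem}\label{thm:main}
For all $B\ge1$, $\gamma\in(0,1/2]$ and $\eps>0$ there is a $k_0$ such that the following holds for every fixed $k\ge k_0$ and $\alpha>0$ and all sufficiently large $d$. On every instance that is bounded by $B$ and matches $k$ moments, testing, or learning with advantage $\alpha$, in space $S\le d^{2-\gamma-\eps}$ requires more than $d^{\gamma k}$ samples.
\end{theorem}

\begin{corollary}
Fix $\gamma\in(0,1]$. Consider possibly improper learners with space $d^{2-\gamma}$ and inputs $x\sim N(0,I_d)$.
\begin{enumerate}
\item[(a)] For every small enough constant $\alpha>0$, agnostically learning halfspaces to error $\mathrm{OPT}+\alpha$ requires $d^{\Omega(\gamma/\alpha^2)}$ samples.
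\item[(b)] For every large enough constant $k$, learning a Boolean function computed by one hidden layer of $k+1$ threshold units to error $0.49$ requires $d^{\gamma k/2}$ samples, even without noise.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $u:\R\to[-1,1]$ be orthogonal, under $N(0,1)$, to all polynomials of degree at most $k$. With a uniform label $y\in\{\pm1\}$, the instance $L(z,y)=1+yu(z)$ is bounded by $2$ and matches $k$ moments, and its inputs are standard Gaussian. A predictor $h$ with error at most $1/2-\alpha$ gives the function $\phi=\ind\{h(x)=y\}$ with advantage $\alpha$.

For (a), there is such a $u$ with $\E[u(Z)\,\mathrm{sign}(Z)]=\Omega(1/\sqrt k)$ \cite{DKPZ21}. So $\mathrm{OPT}\le1/2-2\alpha$ for some $k=\Omega(1/\alpha^2)$. For (b), the Hobby--Rice theorem \cite{HR65} gives such a $u$ with values $\pm1$ and at most $k+1$ sign changes. In both cases, apply Theorem~\ref{thm:main} with $\gamma/2$ in place of both $\gamma$ and $\eps$.
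\end{proof}

Both classes have VC dimension $O(d)$, so without a memory bound $O(d)$ samples suffice for either task.

\paragraph{Comparison to related work:} Discarding runs with a large likelihood, and tracking a high moment of the progress towards one state, are ideas of \cite{Raz17,GRT18}. Simulating passes in parallel comes from \cite{GRT19,LTWY23}. The bound of \cite{LTWY23} degrades doubly exponentially with the number of passes; looking at the first violation over all intervals makes our loss linear. The sequential conditioning in Lemma~\ref{lem:replica} is inspired by Chakrabarti and Regev \cite{CR12}, who show that projections of large sets resemble mixtures of shifted Gaussians. The use of hypercontractivity in Lemma~\ref{lem:spread} is in the spirit of \cite{KR11}, and the recursion in Lemma~\ref{lem:test} resembles that of \cite{KK19}. The one-sided moment bound and the recentering below are what take the place of the extractor property.

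\paragraph{The parameters:} We may assume $\eps\le\gamma$. In this section, asymptotic notation refers to $d\to\infty$ with $B,\gamma,\eps,k$ fixed. Suppose $n\le d^{\gamma k}$, and set
\[ \ell=d^{1-\gamma},\qquad q=\lceil d^{1-\eps/2}\rceil,\qquad R=32\sqrt{\ell/d},\qquad\tau=d^{-\eps/10}. \]
Then $\ell\le q$, and both $R/\tau^2$ and $q/(d\tau^2)$ are $d^{-\Omega(1)}$. Lemma~\ref{lem:spread} gives $\kappa=O(d^{-\gamma(k+1)})$. We also have
\begin{equation}\label{eq:small}
S+d\ln d+nq^2d^{-\gamma(k+1)}=o(q\ell).
\end{equation}

Call a sequence of samples \emph{regular} if, for every vector $m$ with $|m|\le R$,
\[ \sum_{i:\ |\ip{m}{x_i}|\ge\tau}x_ix_i^{\top}\ \preceq\ 16d\,I . \]

\begin{lemma}\label{lem:regular}
Under every $\DD_\theta$, the stream is regular with probability at least $1-e^{-d}$.
\end{lemma}

\begin{proof}
Let $N=\lfloor16dR^2/\tau^2\rfloor+1=d^{1-\Omega(1)}$. A $d\times N$ Gaussian matrix has norm greater than $4\sqrt d$ with probability at most $e^{-2d}$. Under $\DD_\theta$ this probability grows by a factor of at most $B^N$. So, except with probability $(nB)^Ne^{-2d}\le e^{-d}$, every set of at most $N$ samples has $\sum x_ix_i^\top\preceq16dI$. In that case no $m$ with $|m|\le R$ has $|\ip m{x_i}|\ge\tau$ for $N$ indices, because $N\tau^2>16dR^2$.
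\end{proof}

\paragraph{The budget:} Let $\eta=2^{-11}$ and $\chi(u)=\eta(|u|-\tau)_+^2$. For a regular sequence $x_1,\dots,x_t$ and $|m|\le R$, the remaining budget of $m$ is
\[ H_t(m)=\frac d{64}|m|^2-\sum_{i\le t}\chi(\ip m{x_i}). \]
By regularity, the second derivative of the sum along any line in the ball is at most $32\eta d=d/64$. So $H_t$ is $(d/64)$-strongly convex, with minimum $H_t(0)=0$. For $a\in\R^d$, define
\[ F_t(a)=\max_{|m|\le R}\big(\ip am-H_t(m)\big)+\frac{16}d\big(|a|-\sqrt{\ell d}\big)_+^2, \]
and let $m_t(a)$ be the maximizer.

\begin{lemma}\label{lem:budget}
On regular sequences the following hold.
\begin{enumerate}
\item[(i)] $F_t(0)=0$, and $F_t(a)\ge F_0(a)=16|a|^2/d$.
\item[(ii)] $F_t(a)\ge F_{t-1}(a)+\chi(\ip{m_{t-1}(a)}{x_t})$.
\item[(iii)] If $|a|\le\sqrt{\ell d}$, then $F_t(a+h)\le F_t(a)+\ip h{m_t(a)}+48|h|^2/d$ for all $h\in\R^d$.
\end{enumerate}
\end{lemma}

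\begin{proof}
The formula for $F_0$ is a direct computation, and the rest of (i) follows from $0\le H_t\le H_0$. For (ii), substitute $m=m_{t-1}(a)$ in the definition of $F_t$. For (iii), strong convexity shows that $\ip am-H_t(m)$ is below its maximum by at least $\frac d{128}|m-m_t(a)|^2$. Adding $\ip hm$ therefore raises the maximum by at most $\ip h{m_t(a)}+32|h|^2/d$. The last term of $F_t(a+h)$ is at most $16|h|^2/d$.
\end{proof}

The next lemma replaces Lemma~\ref{lem:replica}. It says that if $\theta$ is concentrated around a possibly random center $m$, then the charge $\chi$ pays for the progress. Let $C_2=201^2$.

\begin{lemma}\label{lem:core}
Let $k\ge k_0(B,\eps)$. Let $(\theta,m)$ be a random pair such that the law of $\theta$ is spread, $|m|\le R$, and $\E[(\theta-m)(\theta-m)^\top]\preceq(C_2/q)I$. Then the function $p(x)=\E_{(\theta,m)}[L_\theta(x)e^{-\chi(\ip mx)}]$ satisfies
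\[ \E_0\,p^q\le1+O(q^2d^{-\gamma(k+1)}). \]
\end{lemma}

We first prove the theorem assuming this lemma.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We have $\delta_0=o(1)$ by Lemma~\ref{lem:regular}, and $n\kappa=o(1)$. By Lemma~\ref{lem:learn}, and Lemma~\ref{lem:test} with $J=1$, it suffices to show that the instance is $(n,S,\ell)$-hard. Fix a program and a set $G=G_{t^*,v^*}$ with $\pi(G)>e^{-4\ell}$, and let $g=\ind_G/\pi(G)$.

Let $\mathcal A=\sqrt{d/q}\cdot\mathbb Z^d$, and note that $\sum_{a\in\mathcal A}e^{-q|a|^2/d}\le2^d$. Our progress measure is
\[ Y_{t,v}(a)=\E_0\Big[\int g(\theta)\,w_t(\theta)\,e^{\ip a\theta-F_t(a)}\,d\pi(\theta)\ \Big|\ V_t=v\Big],\qquad \Phi_t=\E_0\sum_{a\in\mathcal A}Y_{t,V_t}(a)^q. \]
Irregular sequences contribute zero. Since $F_{t^*}(0)=0$, we have $Y_{t^*,v^*}(0)>e^\ell$, and so
\begin{equation}\label{eq:final}
\Pr_0[V_{t^*}=v^*]\le e^{-q\ell}\,\Phi_{t^*}.
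\end{equation}
Recall that $\E_\pi e^{\ip a\theta}\le e^{|a|^2/(2d)}$. H\"older's inequality with exponents $16/15$ and $16$ gives $Y_{0,V_0}(a)\le e^{\ell/4-8|a|^2/d}$. Hence $\Phi_0\le2^de^{q\ell/4}$.

Now fix a state $v$ at time $t-1$. Let $\bar Y(a)\le Y_{t-1,v}(a)$ be defined in the same way, with $\bar w_{t-1}$ in place of $w_{t-1}$. When $\bar Y(a)>0$, dividing its integrand by $\bar Y(a)$ defines a probability distribution on $(x_1,\dots,x_{t-1},\theta)$. Under this distribution, consider the pair $(\theta,m)$ with $m=m_{t-1}(a)$, and let $p_a\le B$ be the function $p$ that Lemma~\ref{lem:core} associates with it. By Lemma~\ref{lem:budget}(ii), exactly as in \eqref{eq:step}, $Y_{t,v'}(a)\le\E_0[\bar Y(a)p_a(x_t)\mid V_t=v']$. Here $\bar Y$ and $p_a$ belong to the state $V_{t-1}$. Jensen's inequality gives
\[ \Phi_t\le\E_{V_{t-1}}\sum_{a\in\mathcal A}\bar Y(a)^q\ \E_0\,p_a^q . \]
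By Lemma~\ref{lem:budget}(i) and $g\bar f_{t-1,v}\le e^{5\ell}$, the density $\nu_a$ of $\theta$ satisfies
\begin{equation}\label{eq:density}
\bar Y(a)\,\nu_a(\theta)\le e^{5\ell+\ip a\theta-16|a|^2/d}.
\end{equation}
We split the points $a\in\mathcal A$ into three classes.

\emph{Small points} are those with $\bar Y(a)<1$. If $|a|>\sqrt{\ell d}$, then integrating \eqref{eq:density} gives $\bar Y(a)\le e^{-|a|^2/d}$, so $a$ is small. At most $(2d+1)^d$ points have $|a|\le\sqrt{\ell d}$. So the small points contribute at most $B^q(2^d+(2d+1)^d)=e^{O(d\ln d)}$.

\emph{Dominated points} are those with $\bar Y(a+h)>\bar Y(a)\,e^{2d/q+|h|^2/d}$ for some $h\in\mathcal A$. As $q=o(d)$, they contribute at most
\[ B^qe^{-2d}\sum_{a,h\in\mathcal A}\bar Y(a+h)^qe^{-q|h|^2/d}\le e^{-d}\sum_{a\in\mathcal A}\bar Y(a)^q . \]

\emph{The remaining points} satisfy the hypotheses of Lemma~\ref{lem:core}. Indeed, $\nu_a$ is spread by \eqref{eq:density}, since $\bar Y(a)\ge1$. Let $\xi=\theta-m$. As $|a|\le\sqrt{\ell d}$, Lemma~\ref{lem:budget}(iii) gives, for $h\in\mathcal A$,
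\[ \E\,e^{\ip h\xi}\le e^{48|h|^2/d}\ \bar Y(a+h)/\bar Y(a)\le e^{2d/q+49|h|^2/d}. \]
Any $h\in\R^d$ of length $d/\sqrt q$ is a convex combination of the corners of its lattice cell, which have length at most $2d/\sqrt q$. By convexity, $\E e^{\pm\ip h\xi}\le e^{198d/q}$. Now \eqref{eq:mgf} gives $\|\ip h\xi\|_2\le201d/q$, which is the required bound on $\E\xi\xi^\top$.

Adding the three classes, $\Phi_t\le(1+O(q^2d^{-\gamma(k+1)}))\,\Phi_{t-1}+e^{O(d\ln d)}$. By \eqref{eq:small}, it follows that $\Phi_{t^*}\le e^{q\ell/4+o(q\ell)}$. Finally, \eqref{eq:final} gives $\Pr_0[V_{t^*}=v^*]\le e^{-q\ell/2}<e^{-3S-4\ell}$.
\end{proof}

We now give the remaining proof. We write $p-1$ as a sum of two functions. One has a small Hessian, and the other has the one-sided property used in Lemma~\ref{lem:replica}.

\begin{proof}[Proof of Lemma~\ref{lem:core}]
Let $\xi=\theta-m$. Fix an even integer $b\ge20/\eps$, so that $\tau^b\le d^{-2}$.

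\emph{Step 1: a correction term.} For constants $A$ and $\omega\in(0,1]$, let
\[ \Psi(\mu)=A\int_0^1\sin^b(\omega u\mu)\,du,\qquad\psi(\mu)=\E\,\Psi(\mu+iZ). \]
Choose $A=A(B,b)$ so that $\Psi(\mu)\ge2B\min\{1,\omega|\mu|\}^b$ for real $\mu$. On the real line, $\psi$ is real and bounded, and $|\psi''|$ is at most $\omega^2$ times a constant depending only on $A$ and $b$. Choose $\omega$ so that $|\psi''|\le1/(16C_2)$. None of these choices depends on $k$, and we set
\[ k_0=\max\{b,\ 144B/\eta,\ 144/\omega^2\}. \]

Let $\zeta$ be a centered Gaussian vector with covariance $\Sigma$. Let $\tilde\zeta$ be a standard Gaussian vector multiplied by a symmetric, possibly complex, square root of $\Sigma-I$. Then $\E\prod_j\psi(\mu_j+\zeta_j)=\E\prod_j\Psi(\mu_j+\tilde\zeta_j)$, and likewise for derivatives. It suffices to check this when $\Psi$ is replaced by exponentials, where it is immediate.

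We apply this first in one dimension. For real $u$ and complex $z$ we have $|\sin(u+z)-\sin u|\le|z|e^{|z|}$ and $\mathrm{Re}(u+z)^b\ge u^b/2-O(|z|^b)$. So, for real $\mu$ and $|v-1|\le 2\tau^2$,
\begin{equation}\label{eq:psi}
\E\,\psi(\mu+\sqrt vZ)\ge B\min\{1,\omega|\mu|\}^b-O(\tau^b).
\end{equation}
We now write $p=1+p_1+p_2$, where
\[ p_1(x)=\E_\xi\,\psi(\ip\xi x),\qquad p_2(x)=\E_{(\theta,m)}D(x),\qquad D(x)=L_\theta(x)e^{-\chi(\ip mx)}-\psi(\ip\xi x)-1. \]

\emph{Step 2: $\E_0e^{4qp_1}=O(1)$.} For complex $z$ we have $|\Psi(z)|=O(|z|^be^{b|z|})$ and $|\Psi'(z)|=O(|z|^{b-1}e^{b|z|})$. Since $\big||\xi|^2-1\big|\le3R\le\tau^2$, the identity of Step~1 gives $\E_0p_1=O(\tau^b)=O(d^{-2})$. For an independent copy $(\theta',m')$, the Gram matrix of $\xi,\xi'$ differs from $I$ by at most $|\ip\theta{\theta'}|+3R$ in each entry. The same identity and Lemma~\ref{lem:spread} give
\[ \E_0|\nabla p_1|^2=\E\big[\ip\xi{\xi'}\,\psi'(\ip\xi x)\,\psi'(\ip{\xi'}x)\big]=O\big(\E(|\ip\theta{\theta'}|+3R)^{b-1}\big)=O(\tau^{2b-2})=O(d^{-3}). \]
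The Hessian $\E_\xi[\psi''(\ip\xi x)\xi\xi^\top]$ has norm at most $1/(16q)$, so $|\nabla p_1|$ is $1/(16q)$-Lipschitz. Gaussian concentration gives $\E_0\exp\big(64q^2(|\nabla p_1|-\E_0|\nabla p_1|)^2\big)\le\sqrt2$. The Maurey--Pisier inequality \cite{Pis86} states that $\E e^{F-\E F}\le\E e^{2|\nabla F|^2}$ for a Lipschitz function $F$ of a standard Gaussian vector. Applying it to $F=4qp_1$ completes this step.

\emph{Step 3: $\E_0e^{4qp_2}=O(1)$.} We first bound $U$. In the Hermite expansion of $L$ we have $|a_j|\le\sqrt B$, and
\[ \big|\E\,h_j(\mu+\sqrt{1-\delta}\,Z)\big|=\frac{|\E(\mu+i\sqrt\delta Z)^j|}{\sqrt{j!}}\le\big(2|\mu|/\sqrt j+2\sqrt\delta\big)^j. \]
Let $\delta\le\tau^2$. If $2|\mu|/\sqrt k+2\tau\le1/2$, sum over $j>k\ge b$. Otherwise use $U\le B$. In both cases,
\begin{equation}\label{eq:U}
U(\mu,\delta)\le1+B\min\big\{1,\ 4|\mu|/\sqrt k+4\tau\big\}^b .
\end{equation}

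Let $A'=O(1)$ be an upper bound on $|D|$, and let $Q=\lceil8A'q\rceil$. Fix a subspace $W$ of dimension at most $2Q$ and an arbitrary value of $\Pi_Wx$. We claim that the expectation of $D(x)$, over $(\theta,m)$ and the rest of $x$, is at most $O(d^{-2})$.

By Lemma~\ref{lem:spread} with a large constant $j$, we have $\delta:=|\Pi_W\theta|^2\le\tau^2$ except with probability $O(d^{-2})$. Fix such a pair $(\theta,m)$, and put
\[ \mu_1=\ip m{\Pi_Wx},\qquad\mu_2=\ip\xi{\Pi_Wx},\qquad\Delta=(|\mu_1|-2\tau)_+ . \]
Except with probability $2e^{-\tau^2/(2R^2)}=O(d^{-2})$, we have $|\ip mx-\mu_1|\le\tau$, and then $\chi(\ip mx)\ge\eta\Delta^2$. So the first term of $D$ has expectation at most $U(\mu_1+\mu_2,\delta)\,e^{-\eta\Delta^2}+O(d^{-2})$. By \eqref{eq:U} and the choice of $k_0$,
\begin{align*}
U(\mu_1+\mu_2,\delta)&\le1+B\min\{1,12\Delta/\sqrt k\}^b+B\min\{1,12|\mu_2|/\sqrt k\}^b+B(36\tau)^b\\
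&\le1+\eta\Delta^2+B\min\{1,\omega|\mu_2|\}^b+O(d^{-2}).
\end{align*}
Since $(1+\eta\Delta^2)e^{-\eta\Delta^2}\le1$, the first term of $D$ has expectation at most $1+B\min\{1,\omega|\mu_2|\}^b+O(d^{-2})$. The variable $\ip\xi x$ is Gaussian with mean $\mu_2$ and variance within $\delta+3R\le2\tau^2$ of $1$. Subtracting \eqref{eq:psi} proves the claim.

Now expand $\E_0(1+p_2/A')^Q$ using $Q$ independent copies of $(\theta,m)$. Each factor $1+D/A'$ is nonnegative. As in Lemma~\ref{lem:replica}, remove the factors one at a time, taking $W$ to be the span of the earlier copies of $\theta$ and $m$. The claim gives $\E_0(1+p_2/A')^Q\le(1+O(d^{-2}))^Q=O(1)$. This completes the step, since $\ln(1+u)\ge u/2$ on $[0,1]$ implies $e^{4qp_2}\le1+(1+p_2/A')^Q$.

\emph{Step 4: conclusion.} By Cauchy--Schwarz, $\E_0p^{2q}\le\E_0e^{2q(p_1+p_2)}=O(1)$. Let $\nu$ be the law of $\theta$, so that $p\le p_\nu$. By \eqref{eq:bulk} and Cauchy--Schwarz again,
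\[ \E_0p^q\le1+q^2\kappa+O\big(\Pr_0[p_\nu>1+1/q]^{1/2}\big). \]
It remains to see that this probability is smaller than any fixed power of $1/d$. Split $p_\nu-1$ at Hermite degree $j$, for a large constant $j$. By the expansion in \eqref{eq:corr} and Lemma~\ref{lem:spread}, the part of degree above $j$ has second moment $O(d^{-\gamma j})$. The other part has $L^2$ norm at most $\sqrt\kappa=O(d^{-2})$, and hence $L^j$ norm $O(d^{-2})$ by hypercontractivity. Markov's inequality bounds the probability by $O(d^{2-\gamma j}+d^{-j})$.
\end{proof}

\section{Conclusions}

We proved that matching $k$ moments forces $d^{\Omega(k)}$ samples on every streaming algorithm whose space is polynomially below $d^2$. In particular, the efficiency of constant-space entropy estimation on finite alphabets does not carry over even to simple parametric families in high dimension.

The main open problem is the exact tradeoff for $d^{3/2}<S<d^2$, where our exponent falls from $k/2$ to $0$. We conjecture that the true exponent stays at $k/2-O(1)$ for all $S\le d^{2-\Omega(1)}$. Two restrictions in our results also remain. Theorem~\ref{thm:main} needs $k$ to be large compared with the bound on the likelihood ratio, and our lower bounds for testing and entropy estimation are proved for one pass only.

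\appendix

\section{Proof of Lemma~\ref{lem:mixture}}\label{app:mix}

The monic Hermite polynomial $\He_r$ has $r$ simple real roots, all in $[-2\sqrt r,2\sqrt r]$. Gauss--Hermite quadrature gives a random variable $X$, supported on these roots, with the same first $2r-1$ moments as $Z$. Let $\sigma=1/(8r)$ and $\rho=\sqrt{1-\sigma^2}$. Our mixture is the law of $\rho X+\sigma Z$, which also matches $2r-1$ moments.

Let $g_{\mu,\delta}$ be the density of $N(\mu,1-\delta)$ with respect to $N(0,1)$:
\[ g_{\mu,\delta}(z)=\frac1{\sqrt{1-\delta}}\exp\left(\frac{z^2}2-\frac{(z-\mu)^2}{2(1-\delta)}\right). \]
The symmetry of the Ornstein--Uhlenbeck kernel gives $L(z)=\E\,g_{\rho z,\rho^2}(X)$, and hence $U(\mu,\delta)=\E\,g_{\rho\mu,\rho^2\delta}(X)$. In particular $L\le8re^{2r}\le C^r$, which also gives the bound on $U$ for $\delta\ge1/2$. By continuity, it remains to show that $g=g_{\mu,\delta}$ satisfies $\E g(X)\le1+(C\delta)^r$ for $0<\delta\le1/2$.

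Let $\beta=\delta/(1-\delta)\le2\delta$. The function $g$ is a multiple of $\exp(-\beta(z-\mu/\delta)^2/2)$, so
\[ g^{(2r)}(z)=\beta^r\,\He_{2r}\big(\sqrt\beta(z-\mu/\delta)\big)\,g(z). \]
This is negative only when the argument of $\He_{2r}$ lies in $[-\sqrt{8r},\sqrt{8r}]$. There we have $|\He_{2r}|\le(32r)^r$ and $(\delta z-\mu)^2\le8r\delta(1-\delta)$. Since $(1-\delta)^2z^2\le2(z-\mu)^2+2(\delta z-\mu)^2$, we get $\frac{(z-\mu)^2}{2(1-\delta)}\ge z^2/8-2r$. Therefore
\[ -g^{(2r)}(z)\le(Cr\delta)^re^{3z^2/8}\qquad\text{for all }z\in\R. \]

Let $\tilde g$ be the polynomial of degree less than $2r$ that agrees with $g$ to first order at the roots of $\He_r$. The remainder formula for Hermite interpolation gives $g(z)-\tilde g(z)=g^{(2r)}(z')\,\He_r(z)^2/(2r)!$ for some $z'$ with $|z'|\le\max\{|z|,2\sqrt r\}$. We have $\E g(X)=\E\tilde g(X)=\E\tilde g(Z)$ and $\E g(Z)=1$. Hence
\[ \E g(X)-1\le\frac{(Cr\delta)^re^{3r/2}}{(2r)!}\ \E\Big[e^{3Z^2/8}(|Z|+2\sqrt r)^{2r}\Big]. \]
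The last expectation equals $2\E(2|Z|+2\sqrt r)^{2r}\le(Cr)^r$, and $(2r)!\ge(2r/e)^{2r}$. So the right-hand side is at most $(C\delta)^r$. \qed

\section{Upper Bounds for Entropy Estimation}\label{app:upper}

Let $\mathcal M_{d,r}$ be the class of distributions of $z\theta+x'$, where $\theta$ is a unit vector, $x'$ is a standard Gaussian on $\theta^\perp$, and $z$ is an independent mixture of at most $r$ Gaussians. The means of the components lie in $[-2\sqrt r,2\sqrt r]$, and their common standard deviation lies in $[1/(8r),1]$. This class contains $\DD_0$ and the distributions $\DD_\theta$ of Theorem~\ref{thm:mix}. So, for fixed $r\ge2$, estimating entropy on it requires $\Omega(d^r/\log d)$ samples with $O(1)$ words, and $\Omega(d^2)$ bits with $O(d)$ samples. Standard methods match both bounds up to a factor $\log d$.

\begin{lemma}
For fixed $r$, entropy on $\mathcal M_{d,r}$ can be estimated to within one bit in one pass, with probability $2/3$, using either $O(d)$ samples and $O(d)$ words, or $O(d^r)$ samples and $O(1)$ words.
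\end{lemma}

\begin{proof}
Any two members of the class differ only within a plane. Their parameters in that plane range over a compact set, on which density and entropy are continuous. So a small enough constant total variation distance forces the entropies to be within one bit, and the class has a net of size $e^{O(d)}$ at any constant distance. Minimum distance selection from this net \cite{DL01} needs $O(d)$ samples, which we store. One word per sample suffices, because resampling a point uniformly within its cell of a fine enough grid changes its law by $1/\mathrm{poly}(d)$.

For the second bound we use partial traces of Hermite tensors, as in \cite{HSSS16}. Let $\varphi$ be the density of $N(0,I_d)$ and $\triangle$ the Laplacian. Define
\[ T_j=\frac{\triangle^{j/2}\varphi}{\varphi}\quad(j\text{ even}),\qquad T_j=-\frac{\nabla\triangle^{(j-1)/2}\varphi}{\varphi}\quad(j\text{ odd}). \]
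With $b_j=\E\,\He_j(z)$, the mean of $T_j$ is $b_j$ for even $j$ and $b_j\theta$ for odd $j$. Each coordinate of $T_j$ is the inner product of the Hermite tensor of order $j$ with a tensor of squared norm $d^{\lfloor j/2\rfloor}$, so $\E_0|T_j|^2\le j!\,d^{\lceil j/2\rceil}$. By Cauchy--Schwarz and hypercontractivity, the same bound holds up to a constant whenever the likelihood ratio has bounded $L^2$ norm, as it does on $\mathcal M_{d,r}$. Thus $O(d^{\lceil j/2\rceil})$ samples estimate the mean of $T_j$ to any constant accuracy, and the running sum fits in $O(1)$ words. Doing so for $j\le2r$ gives the first $2r$ moments of either $z$ or $-z$ to any constant accuracy.

These moments determine the mixture \cite{Lin89}. Indeed, suppose $X+\sigma Z$ and $X'+\sigma'Z$ share $2r$ moments, where $\sigma\le\sigma'$ and $X$ has at most $r$ atoms. Then so do $X$ and $X'+\sqrt{\sigma'^2-\sigma^2}Z$. Integrating the square of the polynomial that vanishes at the atoms of $X$ shows that both variables are supported on those atoms, and so they have the same law. By compactness, constant accuracy in the moments determines the entropy to within one bit.
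\end{proof}

\end{document}
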